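\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ed}{\mathcal E}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\tp}{tp}

\title[The complexity of topological conjugacy]{The exact complexity of topological conjugacy for smooth dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Two diffeomorphisms $f,g$ of a manifold $M$ are \emph{topologically conjugate}, written $f\sim_{top}g$, if $\Phi\circ f=g\circ\Phi$ for some homeomorphism $\Phi$ of $M$. In 1962 Smale \cite{Sm} asked for a classification of diffeomorphisms up to this relation. Foreman and Gorodetski \cite{FG} proved that no classification by Borel numerical invariants exists in dimension at least two. They also proved that in dimension at least five $\sim_{top}$ is at least as complicated as isomorphism of countable graphs, and hence is not Borel.

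These results are lower bounds, and they leave open how hard Smale's problem actually is. We answer that question in every dimension greater than one.

\subsection{Anti-classification: Main results}

Manifolds are assumed smooth, Hausdorff and second countable. The space $\Diff^r(M)$ has the weak $C^r$ topology, and $\Diff^0(M)=\Homeo(M)$. An \emph{orbit equivalence relation} is one induced by a Borel action of a Polish group on a standard Borel space. It is \emph{complete} if every orbit equivalence relation is Borel reducible to it.

\begin{theorem}\label{t.main}
Let $M$ be a manifold of dimension at least $2$ and let $0\le r\le\infty$. Then $\sim_{top}$ on $\Diff^r(M)$ is Borel bireducible with the complete orbit equivalence relation.
\end{theorem}

Thus classifying the $C^\infty$ diffeomorphisms of the $2$-sphere is exactly as hard as classifying all compact metric spaces up to homeomorphism. Raising the dimension or lowering the smoothness adds no difficulty. The restriction on the dimension is necessary: on the interval and the circle, conjugacy is classifiable by countable structures, and the complete relation is not (see \cite{Hj,BV,Pe}).

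The diffeomorphisms we construct are time-one maps of gradient flows, as close to the identity as we wish. On a closed manifold they lie on the boundary of the set of Morse--Smale diffeomorphisms (Remark \ref{r.MS}). So Theorem \ref{t.main} and its proof give the exact complexity in Questions 2 and 4 of \cite{FG}.

The proof has two further consequences.

\begin{theorem}\label{t.continua}
Homeomorphism of continua in $\R^2$ is Borel bireducible with the complete orbit equivalence relation.
\end{theorem}

\begin{theorem}\label{t.unitary}
Every Polish group is a topological quotient of a closed subgroup of the unitary group $U(\ell^2)$ with the strong operator topology.
\end{theorem}

Theorem \ref{t.continua} determines the complexity of the classification of continua in $[0,1]^n$ for all $n\ge2$, a problem studied in \cite{CG2,DV}. Theorem \ref{t.unitary} answers a question of Kechris. The abelian case is due to Gao and Pestov \cite{GP}.

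\subsection{Earlier work}

The extension of non-Borelness to manifolds of all dimensions is announced in \cite{FG}; according to \cite{Pe} it was also obtained by Vejnar. Hjorth \cite{Hj} showed that conjugacy of homeomorphisms of the square is not classifiable by countable structures. Peng \cite{Pe} proved the same for $C^\infty$ diffeomorphisms in dimension at least two, by reducing the relation $[0,1]^{\N}/c_0$ to $\sim_{top}$. To our knowledge, graph isomorphism and $[0,1]^\N/c_0$ were the best lower bounds available. Both are special cases of Theorem \ref{t.main}.

Completeness was known for homeomorphism of compact metric spaces \cite{Zi}, of continua \cite{CG1} and of Peano continua \cite{Ci}. It was also known for conjugacy of homeomorphisms of the Hilbert cube \cite{BV} and of minimal compact systems \cite{DDSWY}. None of these results bounds the dimension of the spaces involved.

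We borrow several ideas. Putting slow, distinguishable dynamics on a sequence of small discs, and multiplying by a torus to raise the dimension, come from \cite{FG}. Using continuity along a limit segment to express that a sequence tends to zero appears in \cite{Hj,Pe}. Approximating a compact space by isolated points is standard in this subject; see for example \cite{Zi}. Presenting Polish groups as quotients of completed free groups, with estimates based on nested cancellations, goes back to Ding and Gao \cite{DG,Di}, and retractions similar to our $\delta_k$ are used in \cite{DLP}. The new ingredients are a presentation by actions on trees and its realization in the plane.

\subsection{Reductions}

A \emph{Borel reduction} of an equivalence relation $E$ on $X$ to an equivalence relation $E'$ on $X'$ is a Borel map $f:X\to X'$ such that $x\,E\,x'$ if and only if $f(x)\,E'\,f(x')$. Two relations are \emph{bireducible} if each reduces to the other. Complete orbit equivalence relations exist; see \cite{Gao} for this and other background.

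The group $\Homeo(M)$ is Polish and acts continuously on itself by conjugation. The inclusion of $\Diff^r(M)$ into $\Homeo(M)$ therefore reduces $\sim_{top}$ to an orbit equivalence relation. So Theorem \ref{t.main} follows from the next statement.

\begin{theorem}\label{t.reduction}
Let $\dim M\ge2$, and let $E$ be an orbit equivalence relation on $X$. There is a Borel map $\mathbf R:X\to\Diff^\infty(M)$ such that
\[x\,E\,x'\quad\text{if and only if}\quad \mathbf R(x)\sim_{top}\mathbf R(x').\]
The maps $\mathbf R(x)$ are time-one maps of gradient flows supported in a fixed ball. They can be taken in any given neighborhood of the identity.
\end{theorem}

In Section \ref{s.trees} we describe an arbitrary Polish group by a sequence of trees and prove Theorem \ref{t.unitary}. In Section \ref{s.plane} we turn the trees into a colored discrete subset of the plane. Section \ref{s.diffeo} proves Theorems \ref{t.reduction} and \ref{t.continua}, and Section \ref{s.questions} lists some questions. Throughout, $\N=\{1,2,\dots\}$.

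\section{Polish groups and trees}\label{s.trees}

\subsection{Statement of the result}\label{ss.statement}

Suppose a countable group $F$ acts on countable trees $B_1,B_2,\dots$ with base vertices $o_1,o_2,\dots$. Let $\Ed_m$ be the set of oriented edges of $B_m$, and let $\Ed=\bigsqcup_m\Ed_m$. Let $N$ be the closure of the image of $F$ in the group of permutations of $\Ed$, under pointwise convergence. Then $N$ is a Polish group acting on each $B_m$. Put
\[|h|_m=\dist(o_m,ho_m),\qquad H=\{h\in N: 2^{-m}|h|_m\to0\}.\]
Each $|\cdot|_m$ is symmetric and subadditive, so $H$ is a subgroup of $N$.

\begin{theorem}\label{t.trees}
Let $G$ be a Polish group and let $G_1,G_2,\dots$ be open subgroups. There is a countable group $F$, acting vertex-transitively on countably infinite trees $B_m$, such that:
\begin{enumerate}
\item the stabilizers $K_m\le F$ of the vertices $o_m$ decrease, and each edge in $\Ed$ is fixed by some $K_m$;
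\item each $\Ed_m$ has an $N$-invariant linear order;
\item $F\le H$, and there is a surjective homomorphism $\phi:H\to G$ that maps the stabilizer of $o_m$ in $H$ into $G_m$ for every $m$.
\end{enumerate}
\end{theorem}

Here is the idea. The group $F$ is free, and its generators of level $k$ represent elements of a very small neighborhood $V_k$ of $1\in G$. A word in these generators can be large in $G$ for two reasons: many small letters add up, or conjugation magnifies a small letter. The tree $B_m$ counts the letters of level at most $m$. It lets a pair $y,y^{-1}$ cancel only when the word between them is too small for $y$ to magnify. Hence a word that is short in all the trees is small in $G$.

\subsection{The free group}\label{ss.free}

Let $F$ be free on generators $s_{k,i}$, where $k,i\ge0$. A \emph{letter} is an element $y=s_{k,i}^{\pm1}$. Its \emph{level} is $\lev y=k$ and its \emph{index} is $\ind y=\max(k,i)$. Let $T_m$ be the finite set consisting of $1$ and the letters of index at most $m$.

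We choose a base $G=V_0\supseteq V_1\supseteq\cdots$ of symmetric open neighborhoods of $1$, together with a homomorphism $\phi:F\to G$. Once $V_m$ is chosen, define $\phi$ on level $m$ so that $\{\phi(s_{m,i}):i\ge0\}$ is a dense subset of $V_m$. Then choose $V_{m+1}\subseteq V_m\cap G_{m+1}$ so small that the following holds.
\begin{quote}
$(*)$ Take a product of at most $2^{m+3}$ factors, each either an element of $V_{m+1}$ or of the form $\phi(y)$ with $y\in T_m$. If the $y$'s that occur multiply, in order, to $1\in F$, then the product lies in $V_m$.
\end{quote}
This is possible by continuity, since there are only finitely many patterns of such products.

For $m\ge1$, let $K_m$ be the subgroup of $F$ generated by the elements
\begin{equation}\label{e.gen}
tut^{-1},\qquad j\ge m,\quad t\in T_mT_{m+1}\cdots T_{j-1},\quad u\text{ a letter with }\lev u>j.
\end{equation}
(When $j=m$ we take $t=1$.) Let $\delta_k$ be the endomorphism of $F$ that deletes the letters of level greater than $k$ and fixes the others. We will use the following properties.
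\begin{enumerate}
\item[(a)] $K_m$ contains all letters of level greater than $m$, and $yK_{m+1}y^{-1}\le K_m$ for $y\in T_m$. In particular $K_{m+1}\le K_m$.
\item[(b)] For each $f\in F$ and each $m$, we have $f^{-1}K_jf\le K_m$ for all large $j$.
\item[(c)] $\phi(K_m)\le G_m$.
\item[(d)] $\delta_k(K_m)\le K_m$ and $\delta_k(K_k)=\{1\}$. Hence $\bigcap_mK_m=\{1\}$.
\end{enumerate}
Properties (a) and (d) are read off from \eqref{e.gen}. Property (b) follows by applying (a) once for each letter of $f$. For (c), repeated use of $(*)$ shows that $\phi$ sends each generator \eqref{e.gen} into $V_m\subseteq G_m$.

\subsection{Construction of the trees}\label{ss.trees}

For a letter $y$ of level at most $m$, put
\[L_m(y)=\langle K_{j+1},\ y^{-1}K_{j+1}y\rangle,\qquad\text{where } j=\max(m,\ind y).\]
By (a), $L_m(y)\le K_j\le K_m$. Also $yL_m(y)y^{-1}=L_m(y^{-1})$, and
\begin{equation}\label{e.wild}
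L_m(y)=L_{m+1}(y)\le K_{m+1}\qquad\text{if }\ind y>m.
\end{equation}

\begin{lemma}\label{l.hnn}
$F$ is the HNN extension of $K_m$ whose stable letters are the generators $s$ of level at most $m$, with associated subgroups $L_m(s)$ and $L_m(s^{-1})$.
\end{lemma}

\begin{proof}
Let $\widetilde F$ be the abstract extension. It is generated by $K_m$ and symbols $\tilde s$, subject to $\tilde sa\tilde s^{-1}=sas^{-1}$ for $a\in L_m(s)$; the right side is an element of $K_m$. Let $\alpha:\widetilde F\to F$ be the natural map. Define $\beta:F\to\widetilde F$ on generators by $\beta(s)=\tilde s$ if $\lev s\le m$, and $\beta(s)=s\in K_m$ otherwise. Then $\alpha\beta$ is the identity, so it suffices to show that $\beta$ is onto. We show that $\beta$ fixes each generator \eqref{e.gen} of $K_m$.

It fixes $u$. Suppose it fixes some $b\in K_{i+1}$ with $i\ge m$, and let $y\in T_i$. If $y=1$ or $\lev y>m$, then $\beta$ fixes $y$ and hence $yby^{-1}$. Otherwise $i\ge\max(m,\ind y)$, so $b\in L_m(y)$, and the defining relations show that $\beta$ fixes $yby^{-1}$. As $yby^{-1}\in K_i$, we can continue down from $i=j-1$ to $i=m$.
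\end{proof}

Let $B_m$ be the Bass--Serre tree of this extension. Its vertex set is $F/K_m$, with $o_m=K_m$, and $fK_m$ is adjacent to $fyK_m$ for every letter $y$ of level at most $m$. Part (1) of Theorem \ref{t.trees} follows from (a) and (b). By (d) we may regard $F$ as a subgroup of $N$.

An \emph{$m$-expression} for $w\in F$ is a factorization
\[w=a_0y_1a_1\cdots y_ra_r,\]
where the $y_i$ are letters of level at most $m$ and the \emph{coefficients} $a_i$ lie in $K_m$. A \emph{pinch} is a place where $y_{i+1}=y_i^{-1}$ and $a_i\in L_m(y_i)$. It can be removed by absorbing $y_ia_iy_{i+1}\in K_m$ into the neighboring coefficients. The normal form theorem for HNN extensions (\cite[IV.2]{LS}, \cite[I.5]{Se}) says that
\begin{equation}\label{e.britton}
|w|_m\le r,\quad\text{with equality if and only if there is no pinch.}
\end{equation}
In particular $|w|_m$ is at most the length of $w$ as a word, so $F\le H$. Together with (d), \eqref{e.britton} also gives
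\begin{equation}\label{e.delta}
|\delta_k(w)|_m\le|w|_m .
\end{equation}

For $h\in H$ put $\|h\|=\sup_m2^{-m}|h|_m$. The next lemma is the main estimate.

\begin{lemma}\label{l.key}
If $w\in F$, $n\ge1$ and $\|w\|<2^{-n}$, then $\phi(w)\in V_n$.
\end{lemma}

\begin{proof}
We have $|w|_n=0$, and $|w|_m\le2^m$ for all $m$. We show by downward induction on $m\ge n$ that $w$ has a pinch-free $m$-expression whose coefficients are all sent into $V_m$ by $\phi$. For $m=n$ such an expression has $r=0$, which proves the lemma. For large $m$, the reduced word of $w$ with trivial coefficients will do.

Suppose $w=a_0y_1a_1\cdots y_ra_r$ is such an $(m+1)$-expression. Then $r\le2^{m+1}$. Absorb the letters of level $m+1$ into the coefficients to get an $m$-expression, and remove pinches until none remain. At every stage, each coefficient is the product of a block of consecutive factors of the original expression.

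We claim that all letters removed in pinches belong to $T_m$. Suppose instead that a pinch removes $y_i$ and $y_{i'}=y_i^{-1}$, where $i<i'$ and $\ind y_i>m$. By \eqref{e.wild}, the element between them satisfies
\[b=a_iy_{i+1}\cdots y_{i'-1}a_{i'-1}\in L_{m+1}(y_i)\le K_{m+1}.\]
This is a pinch-free $(m+1)$-expression for $b$, so $i'-i-1=|b|_{m+1}=0$ by \eqref{e.britton}. But then $y_ia_iy_{i+1}$ is a pinch of the original $(m+1)$-expression, a contradiction.

Each final coefficient is therefore a product of at most $2r+1\le2^{m+3}$ factors. Some are old coefficients or letters of level $m+1$, and $\phi$ sends these into $V_{m+1}$. The rest are letters of $T_m$ that cancel in nested pairs. By $(*)$, $\phi$ sends the coefficient into $V_m$.
\end{proof}

\subsection{Construction of the homomorphism}

\begin{lemma}\label{l.onto}
Let $\rho$ be a homomorphism from $F$ to a Polish group $Q$, with dense image. Suppose that
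\begin{enumerate}
\item[(i)] $\rho(w_n)\to1$ implies $\|w_n\|\to0$;
\item[(ii)] $\rho(u_n)\to1$ whenever the $u_n$ are letters whose levels tend to infinity.
\end{enumerate}
Then there is a continuous surjective homomorphism $\bar\phi:Q\to G$ with $\bar\phi\circ\rho=\phi$.
\end{lemma}

\begin{proof}
By (i) and Lemma \ref{l.key}, $\rho$ is injective and $\phi\circ\rho^{-1}$ is continuous on $\rho(F)$. Polish groups are complete in their two-sided uniformity, so this map extends to a continuous homomorphism $\bar\phi$ on $Q$. By (ii), for every neighborhood $O$ of $1\in Q$, the closure of $\bar\phi(O)$ contains some $V_k$.

Suppose $\bar\phi(Q)$ were covered by countably many closed nowhere dense sets. By the Baire category theorem, the preimage of one of them would contain a translate of some such $O$, which is impossible. So $\bar\phi(Q)$ is a non-meager analytic subgroup. By Pettis' theorem \cite[9.9]{Ke} it is open, and hence closed. It is dense because the letters of level $0$ have dense image. Thus it equals $G$.
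\end{proof}

\begin{lemma}\label{l.polish}
The metric $\|g^{-1}h\|$ induces a Polish group topology on $H$, in which $F$ is dense.
\end{lemma}

\begin{proof}
Let $N_m$ be the stabilizer of $o_m$ in $N$. It is open, and $K_m$ is dense in it. By part (1) of Theorem \ref{t.trees}, the $N_m$ form a decreasing neighborhood base at $1\in N$. Note that $\|h\|<2^{-m}$ implies $h\in N_m$.

Given $g\in H$ and $\varepsilon>0$, choose $n$ with $2^{-m}|g|_m<\varepsilon$ for $m>n$. If $\|h\|$ is small enough then $ghg^{-1}\in N_n$, and so $\|ghg^{-1}\|\le\|h\|+2\varepsilon$. Hence conjugations are continuous, and $H$ is a topological group. If $(h_k)$ and $(h_k^{-1})$ are both Cauchy, then $h_k$ converges in $N$ to some $h$. Passing to the limit in each tree gives $\|h_k^{-1}h\|\to0$ and $h\in H$. So $H$ is completely metrizable.

It remains to prove that $F$ is dense. Let $h\in H$, and choose $f_j\in F\cap hN_j$ for every $j$. Then $f_j\in f_kK_k$ for $j\ge k$. Put $h_k=\delta_k(f_k)$. By (d), $h_k=\delta_k(f_j)$ for all $j\ge k$. Taking $j\ge\max(k,m)$ in \eqref{e.delta} gives $|h_k|_m\le|h|_m$, so
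\[|h^{-1}h_k|_m\le2|h|_m\qquad\text{for all }k,m.\]
For fixed $m$ and large $k$ we have $h_k\in\delta_k(f_m)K_m=f_mK_m$, so $|h^{-1}h_k|_m=0$. Since $2^{-m}|h|_m\to0$, it follows that $\|h^{-1}h_k\|\to0$.
\end{proof}

A letter $u$ has $\|u\|\le2^{-\lev u}$. So Lemma \ref{l.onto} applies to the inclusion of $F$ in $H$. It extends $\phi$ to a continuous surjection $H\to G$, again denoted $\phi$. The subgroup $K_m$ is dense in the open subgroup $H\cap N_m$, and $G_m$ is closed. Hence (c) gives part (3) of Theorem \ref{t.trees}.

\subsection{Ordering the edges}

\begin{lemma}\label{l.order}
For each $m$, the set $F/K_m$ has an $F$-invariant linear order.
\end{lemma}

\begin{proof}
Define the \emph{depth} of a reduced word by $\dep(1)=m$ and
\[\dep(vy)=\max(\dep(v),\ind y)+1\]
when $y$ is a letter and $vy$ is reduced as written. By induction, $v\in T_m\cdots T_{\dep(v)-1}$. In particular there are finitely many words of each depth. Call a reduced word \emph{admissible} if the level of each of its letters is at most the depth of the prefix preceding that letter.

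For admissible $v$ and a letter $y$, let $v\cdot y=v$ if $\lev y>\dep(v)$. Otherwise let $v\cdot y$ be the reduced word for $vy$. In the second case $v\cdot y$ is admissible and $\lev y\le\dep(v\cdot y)$, so $(v\cdot y)\cdot y^{-1}=v$. We thus get a transitive right action of $F$ on the admissible words. Its Schreier graph is a tree with loops attached. The stabilizer of $1$ is therefore generated by the elements $vuv^{-1}$ with $v$ admissible and $\lev u>\dep(v)$, and these belong to $K_m$.

Conversely, $\dep(v)\le i$ and $y\in T_i$ imply $\dep(v\cdot y)\le i+1$. So for $t$ and $u$ as in \eqref{e.gen}, the word $1\cdot t$ has depth at most $j$ and is fixed by $u$. Hence the stabilizer of $1$ is exactly $K_m$.

List the admissible words in order of nondecreasing depth, starting with $1$. We insert them one at a time into a linear order, keeping each letter increasing as a partial map on the finite set inserted so far. Let the next word be $v'=vy$, with last letter $y$. The only new instances of the action are $v\cdot y=v'$, its inverse, and $v'\cdot u=v'$ for $\lev u>\dep(v')$. The letters $u$ fix all earlier words, so they impose no condition. Since $y$ is increasing on the earlier words, we can place $v'$ above every earlier $w\cdot y$ with $w<v$ and below every earlier $w\cdot y$ with $w>v$.

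In the end we have an invariant order on $K_m\backslash F$. Inversion transfers it to $F/K_m$.
\end{proof}

Order the oriented edges of $B_m$ lexicographically, as pairs of vertices. This order is preserved by $F$ and hence by $N$. The proof of Theorem \ref{t.trees} is complete.

\begin{proof}[Proof of Theorem \ref{t.unitary}]
Carry out the construction for $G$, with all $G_m=G$. Put $\psi(w)=\sum_m2^{-m}|w|_m$ for $w\in F$. The distance in a tree is conditionally of negative type, so $e^{-\psi}$ is of positive type by Schoenberg's theorem. Hence there is a unitary representation $\rho$ of $F$ on a separable Hilbert space, with a cyclic unit vector $\xi$, such that $\langle\rho(w)\xi,\xi\rangle=e^{-\psi(w)}$; see \cite[Appendix C]{BHV}. Let $Q$ be the strong closure of $\rho(F)$ in the unitary group.

Condition (i) of Lemma \ref{l.onto} holds because $\|w\|\le\psi(w)$. For (ii), fix $f\in F$ and letters $u_n$ with levels tending to infinity. The numbers $|f^{-1}u_nf|_m$ are uniformly bounded. For each $m$ they vanish for large $n$, by (a) and (b). So $\psi(f^{-1}u_nf)\to0$, that is, $\rho(u_n)\rho(f)\xi\to\rho(f)\xi$. Since $\xi$ is cyclic, $\rho(u_n)\to1$.

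Lemma \ref{l.onto} gives a continuous homomorphism of $Q$ onto $G$. It is open by the open mapping theorem for Polish groups.
\end{proof}

\section{Colored sets in the plane}\label{s.plane}

\subsection{Statement of the result}

Fix an orbit equivalence relation $E$ on $X$. A set $Z\subset\R^2$ is \emph{discrete} if each of its points is isolated in $Z$. We call maps $Z\to\N$ \emph{colorings}.

\begin{theorem}\label{t.plane}
There are a bounded infinite discrete set $Z\subset\R^2$ and a Borel map $x\mapsto c_x$ from $X$ to $\N^Z$ such that the following are equivalent for $x,x'\in X$:
\begin{enumerate}
\item $x\,E\,x'$;
\item there is an orientation preserving homeomorphism $\Phi$ of $\R^2$ with $\Phi(Z)=Z$ and $c_{x'}\circ\Phi=c_x$ on $Z$;
\item there is a homeomorphism $\pi$ of $\overline Z$ with $\pi(Z)=Z$ and $c_{x'}\circ\pi=c_x$ on $Z$.
\end{enumerate}
\end{theorem}

Informally, $Z$ accumulates on a grid of rows and columns indexed by the edges of the trees. The colors at the crossings force a homeomorphism to permute the columns by an element $h\in N$. Each column is prolonged above the grid by a tower, whose height records the distance from its edge to the base vertex. The towers accumulate on a vertical segment, and continuity at the top of that segment forces $h\in H$. The invariant orders allow us, conversely, to realize every $h\in H$ in the plane.

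\subsection{Passing to subsets of $\N$}

\begin{lemma}\label{l.sets}
There are a Polish group $G$ acting continuously on $\N$ and a Borel map $x\mapsto A_x\subseteq\N$ such that $x\,E\,x'$ if and only if $gA_x=A_{x'}$ for some $g\in G$.
\end{lemma}

\begin{proof}
Let $E$ be induced by the Polish group $\Gamma$. Every Borel $\Gamma$-space has an equivariant Borel embedding into a compact metric space with a continuous $\Gamma$-action \cite[Theorem 2.6.6]{BK}. So we may assume that $X$ is such a space. Choose a sequence $(t_n)$ in $X$ whose even terms and odd terms both visit every nonempty open set infinitely often. Form the compact space
\[\widehat X=(X\times\{0\})\cup\{(t_n,1/n):n\in\N\},\]
and identify its isolated points with $\N$. Let $G$ be the closed subgroup of $\Gamma\times\Homeo(\widehat X)$ consisting of the pairs $(\gamma,\beta)$ in which $\beta$ acts on $X\times\{0\}$ as $\gamma$. It acts continuously on $\N$. A permutation $\beta$ of $\N$ arises from a pair with first coordinate $\gamma$ exactly when $\dist(t_{\beta(n)},\gamma t_n)\to0$.

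Let $A_x=\{n_1<n_2<\cdots\}$, where $n_0=0$ and $n_i$ is the least even $n>n_{i-1}$ with $\dist(t_n,x)<1/i$. If $(\gamma,\beta)$ sends $A_x$ to $A_{x'}$, then $\gamma x=x'$ by continuity.

Conversely let $\gamma x=x'$. Let $\beta$ map $A_x$ onto $A_{x'}$ by any bijection. The sequences $(\gamma t_n)_{n\notin A_x}$ and $(t_n)_{n\notin A_{x'}}$ visit every nonempty open set infinitely often. So we can match the complements by back-and-forth, with the $i$-th matched pair at distance less than $1/i$. Then $\dist(t_{\beta(n)},\gamma t_n)\to0$, as required.
\end{proof}

Apply Theorem \ref{t.trees} to this $G$, with $G_m$ the stabilizer of $m\in\N$. Label the vertices of the trees by
\[\nu(ho_m)=\phi(h)(m),\qquad h\in H.\]
By part (3) of that theorem, $\nu$ is well defined, and $\nu(hv)=\phi(h)(\nu(v))$ for every vertex $v$.

\subsection{Contours and heights}\label{ss.contour}

For $e\in\Ed_m$, write $e^-$ and $e^+$ for its initial and terminal vertices, and $\bar e$ for its reverse. The order on $\Ed_m$ orders the edges issuing from each vertex. We use this to walk around the tree.

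In a finite subtree with at least one edge, let the successor of $e$ be the edge that cyclically follows $\bar e$ among the edges of the subtree issuing from $e^+$. Attaching a new leaf inserts the two orientations of the new edge consecutively and changes nothing else. By induction, the successor map is a single cycle, and the resulting cyclic orders agree under inclusion of subtrees. Together they define an $N$-invariant cyclic order on $\Ed_m$. The walk can pass between the two sides of an edge only by crossing it. Therefore:
\begin{equation}\label{e.arcs}
\parbox{0.8\textwidth}{the two open arcs determined by $e$ and $\bar e$ consist of the edges lying on the two sides of $e$.}
\end{equation}

Choose $e_m\in\Ed_m$ with $e_m^-=o_m$. From now on, $<$ is the linear order on $\Ed_m$ obtained by reading the cyclic order starting at $e_m$. Let $\Omega_m=\Z\times\Ed_m$, ordered lexicographically, and put $\omega_m=(0,e_m)$. Order $\Omega=\bigsqcup_m\Omega_m$ so that $\Omega_{m+1}$ lies below $\Omega_m$. Define the \emph{height} of $(n,e)\in\Omega_m$ by
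\[\ell(n,e)=\exp\big(-2^{-m}(|n|+\dist(o_m,e^-))\big).\]
Thus $0<\ell\le1$ and $\ell(\omega_m)=1$.

For $\omega=(n,e)$ and $\omega'=(n',e')$ in $\Omega$, the \emph{type} $\tp_x(\omega,\omega')$ records three things: whether $\omega=\omega'$, the $F$-orbit of the pair $(e,e')$, and whether $\nu(e^-)\in A_x$. There are only countably many possible types. We consider bijections $\sigma$ of $\Omega$ such that
\begin{equation}\label{e.type}
\tp_{x'}(\sigma\omega,\sigma\omega')=\tp_x(\omega,\omega')\qquad\text{for all }\omega,\omega'.
\end{equation}
Such a bijection preserves each $\Omega_m$.

\begin{prop}\label{p.sound}
If a bijection $\sigma$ satisfies \eqref{e.type} and $\ell(\sigma\omega_m)\to1$, then $x\,E\,x'$.
\end{prop}

\begin{proof}
The orbit of $(e,e')$ determines whether $e=e'$. So $\sigma$ induces a bijection $h$ of $\Ed$, which agrees on each pair of edges with some element of $F$.

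Given a finite set of edges, choose $j$ so that $K_j$ fixes all of them, and choose $f\in F$ with $fe_j=he_j$. For $e$ in the set, take $f'\in F$ with $f'e_j=he_j$ and $f'e=he$. Then $f^{-1}f'$ fixes $o_j$, so it lies in $K_j$, and $he=f'e=fe$. Thus $h$ agrees with an element of $F$ on every finite set, and $h\in N$.

Now $\ell(\sigma\omega_m)\le\exp(-2^{-m}|h|_m)$, so $h\in H$. By \eqref{e.type}, the number $m=\nu(o_m)$ lies in $A_x$ if and only if $\phi(h)(m)=\nu(ho_m)$ lies in $A_{x'}$. Hence $\phi(h)A_x=A_{x'}$.
\end{proof}

\begin{prop}\label{p.complete}
If $x\,E\,x'$, there is an order automorphism $\sigma$ of $\Omega$ satisfying \eqref{e.type} for which the function $\lambda(\omega)=\ell(\sigma\omega)/\ell(\omega)$ has these properties:
\begin{enumerate}
\item $\sup_{\Omega_m}|\log\lambda|$ is finite and tends to $0$ as $m\to\infty$;
\item for each $m$ there is a finite nonempty set $\mathcal F_m\subset\Ed_m$ such that $\lambda$ is constant on each open interval between consecutive elements of $\Z\times\mathcal F_m$.
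\end{enumerate}
\end{prop}

\begin{proof}
Since $\phi$ is onto, there is $h\in H$ with $\phi(h)A_x=A_{x'}$. On $\Omega_m$ put
\[\sigma(n,e)=(n+\epsilon(e),he),\qquad \epsilon(e)=\begin{cases}0&\text{if }he\ge he_m,\\1&\text{if }he<he_m.\end{cases}\]
As $h$ preserves the cyclic order, $\sigma$ maps $\{n\}\times\Ed_m$ increasingly onto the half-open interval from $(n,he_m)$ to $(n+1,he_m)$. So $\sigma$ is an order automorphism. It satisfies \eqref{e.type} because $h\in N$ and $\nu$ is equivariant. We compute
\[2^m\log\lambda(n,e)=\big(|n|-|n+\epsilon(e)|\big)+\big(\dist(o_m,e^-)-\dist(h^{-1}o_m,e^-)\big).\]
The right side is at most $1+|h|_m$ in absolute value, which gives (1).

Let $\mathcal F_m$ consist of $e_m$, $h^{-1}e_m$, and both orientations of each edge of the geodesic from $o_m$ to $h^{-1}o_m$. Between consecutive elements of $\Z\times\mathcal F_m$, both $n$ and $\epsilon(e)$ are constant. The difference of distances is a sum of terms $\pm1$, one for each edge of the geodesic, with sign determined by the side of that edge containing $e^-$. By \eqref{e.arcs} it is constant there too.
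\end{proof}

\subsection{Construction of the set $Z$}\label{ss.Z}

Give the elements of $\Omega$ positive weights with sum $1$. Let $J_\omega$ be the open interval whose length is the weight of $\omega$ and whose left endpoint is the total weight of the elements below $\omega$. These intervals are disjoint and ordered like $\Omega$, and their union is dense in $[0,1]$. Those with $\omega\in\Omega_m$ fill densely an open interval $I_m$, and the intervals $I_m$ shrink to $0$.

Let $p_\omega$ be the midpoint of $J_\omega$, and let $P$ be the closure of the set of midpoints. Then $P$ is nowhere dense, and its isolated points are exactly the $p_\omega$.

The \emph{cells} are the following pairwise disjoint open rectangles:
\begin{itemize}
\item the \emph{grid cells} $J_\omega\times(-J_{\omega'})$, for $\omega,\omega'\in\Omega$;
\item the \emph{towers} $J_\omega\times(0,\ell(\omega))$, for $\omega\in\Omega$.
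\end{itemize}
Each cell has a \emph{chart} from $(-1,1)^2$ that is affine and increasing in each coordinate separately. For $j\ge1$ let
\[Y_j=\{(2^{-j-2},\,i2^{-j}): i\text{ odd},\ |i|<2^j\},\]
and let $Y_j^*$ be the reflection of $Y_j$ in the diagonal. These finite sets are pairwise disjoint, miss the axes, and accumulate only on the axes.

Using the charts, copy $Y_j$ into every cell and $Y_j^*$ into every grid cell. Let $Z_j$ and $Z_j^*$ be the unions of these copies, and put $Z=\bigcup_j(Z_j\cup Z_j^*)$. This set is bounded and discrete.

The color $c_x(z)$ records which of the sets $Z_j,Z_j^*$ contains $z$, and whether the cell of $z$ is a tower. If the cell is $J_\omega\times(-J_{\omega'})$, the color also records $\tp_x(\omega,\omega')$. Fix a numbering of the possible colors by $\N$. The map $x\mapsto c_x$ is Borel.

In Theorem \ref{t.plane} it is clear that (2) implies (3). We now prove the other two implications.

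\subsection{Recovering the orbit}

Let $\pi$ be as in (3). Because it preserves colors, it preserves the sets
\[\mathbf V=\bigcap_n\overline{\bigcup_{j\ge n}Z_j},\qquad \mathbf W=\bigcap_n\overline{\bigcup_{j\ge n}Z_j^*}.\]
Each point of $Z_j$ is within $2^{-j}$ of the central vertical segment of its cell. Each point of such a segment is a limit of points $z_j\in Z_j$. It follows that
\[\mathbf V=\overline{\bigcup_\omega\{p_\omega\}\times[-1,\ell(\omega)]},\qquad\text{and likewise}\qquad \mathbf W=[0,1]\times(-P).\]
The components of $\mathbf V$, which we call \emph{columns}, are vertical segments over the points of $P$. The column over $p_\omega$ has top $(p_\omega,\ell(\omega))$, and the column over $0$ has top $(0,1)$. The components of $\mathbf W$ are horizontal segments, which we call \emph{rows}.

The isolated points of $\mathbf V\cap\mathbf W=P\times(-P)$ are the centers of the grid cells. The map $\pi$ permutes the centers, the columns and the rows. Hence there are bijections $\sigma,\tau$ of $\Omega$ with
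\[\pi(p_\omega,-p_{\omega'})=(p_{\sigma\omega},-p_{\tau\omega'}).\]
A center is a limit of points of $Z$, and all nearby points of $Z$ lie in its cell. So $\tp_{x'}(\sigma\omega,\tau\omega')=\tp_x(\omega,\omega')$. Since types record equality, $\tau=\sigma$, and \eqref{e.type} holds.

The closure of the part of $Z$ lying in grid cells is also preserved by $\pi$. It contains the bottom of every column, and no point above the horizontal axis. Since $\pi$ sends endpoints of columns to endpoints of columns, it must send each top above the axis to a top. In particular
\[\pi(p_{\omega_m},1)=(p_{\sigma\omega_m},\ell(\sigma\omega_m)).\]
Let $m\to\infty$. The left side tends to $\pi(0,1)$, which is the top of a column. The first coordinate on the right tends to $0$, because $\sigma\omega_m\in\Omega_m$. So $\pi(0,1)=(0,1)$ and $\ell(\sigma\omega_m)\to1$. By Proposition \ref{p.sound}, $x\,E\,x'$.

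\subsection{Construction of the homeomorphism}

Now suppose $x\,E\,x'$, and take $\sigma$ and $\lambda$ from Proposition \ref{p.complete}. The increasing affine maps $J_\omega\to J_{\sigma\omega}$ together form an increasing bijection of a dense subset of $[0,1]$. Extend it to a homeomorphism $\hat\sigma$ of $\R$ that is the identity outside $(0,1)$. We need two auxiliary functions to adjust the heights of the towers.

First we define $\Lambda:\R\to(0,\infty)$, equal to $1$ outside $\bigcup_mI_m$. On $I_m$ it will be continuous, take values in the convex hull of $\lambda(\Omega_m)$, and equal $\lambda(\omega)$ on the middle half of each $J_\omega$. The intervals $J_\omega$ with $\omega\in\Z\times\mathcal F_m$ accumulate only at the endpoints of $I_m$. On the middle half of each of them put $\Lambda=\lambda(\omega)$. On the closed gap between two consecutive ones, let $\Lambda$ be the constant value given by Proposition \ref{p.complete}(2). (If the gap is a single point, use any value in $\lambda(\Omega_m)$.) Interpolate linearly on the remaining outer quarters.

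Next choose $\eta:\R\to[0,1]$ that vanishes outside $\bigcup_mI_m$, is continuous except at $0$, and satisfies $\eta\ge\ell(\omega)$ on each $J_\omega$. This is possible because on $\Omega_m$ we have $\ell(n,e)\le\exp(-2^{-m}|n|)$, so the heights tend to $0$ at both ends of $I_m$.

Define
\[\Phi(p,q)=\begin{cases}\big(\hat\sigma(p),\ q+(\Lambda(p)-1)\min(q,\eta(p))\big)&\text{if }q\ge0,\\[2pt] \big(\hat\sigma(p),\ -\hat\sigma(-q)\big)&\text{if }q\le0.\end{cases}\]
For each $p$, the second coordinate is an increasing homeomorphism of $\R$ in $q$. So $\Phi$ is a bijection.

Continuity is in question only when $q\ge0$ and $p$ is $0$ or an endpoint of some $I_m$. The correction term is bounded by $|\Lambda(p)-1|\,\eta(p)$. Near an endpoint of $I_m$, the function $\Lambda$ is bounded and $\eta$ tends to $0$. As $p\to0$ we have $\Lambda(p)\to1$, by Proposition \ref{p.complete}(1). Thus $\Phi$ is continuous, and by invariance of domain it is a homeomorphism. It preserves orientation, being the identity on the quadrant $p<0<q$.

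The map $\Phi$ takes the grid cell of $(\omega,\omega')$ onto that of $(\sigma\omega,\sigma\omega')$, respecting charts. On the middle half of the tower of $\omega$ we have $q\le\eta(p)$, so there $\Phi(p,q)=(\hat\sigma(p),\lambda(\omega)q)$. This is the map onto the middle half of the tower of $\sigma\omega$ that respects charts. All points of $Z$ in a tower lie in its middle half. Hence $\Phi(Z)=Z$, and $c_{x'}\circ\Phi=c_x$ by \eqref{e.type}. This completes the proof of Theorem \ref{t.plane}.

\section{Diffeomorphisms in dimension two and higher}\label{s.diffeo}

\subsection{Replacing points by discs}\label{ss.discs}

Let $Z$ and $c_x$ be given by Theorem \ref{t.plane}. Choose radii $r_z>0$, tending to $0$ along an enumeration of $Z$, with $r_z\le\frac15\dist(z,Z\setminus\{z\})$. Let $D_z$ and $D_z^+$ be the closed discs about $z$ of radii $r_z$ and $2r_z$. The discs $D_z^+$ are pairwise disjoint. Fix a closed round disc $\Delta_0$ containing them all, and a larger concentric open disc $\Delta$.

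\begin{lemma}\label{l.straight}
Let $\Phi$ be an orientation preserving homeomorphism of $\R^2$ with $\Phi(Z)=Z$. For each $z\in Z$, let $\kappa_z:D_z\to D_{\Phi(z)}$ be an orientation preserving homeomorphism. Then there is a homeomorphism of $\R^2$, with compact support in $\Delta$, that agrees with $\kappa_z$ on $D_z$ for every $z$.
\end{lemma}

\begin{proof}
We use a standard consequence of the Schoenflies theorem (see \cite{Mo}). Any two orientation preserving embeddings of a closed disc into the interior of a closed disc $D$ differ by a homeomorphism of $D$ that fixes $\partial D$ pointwise. Note also that homeomorphisms of the discs $D_z^+$ fixing their boundaries combine, with the identity elsewhere, into a homeomorphism of the plane. This is because the radii tend to $0$.

Let $S$ be such a combined map that shrinks each $D_z$ towards $z$, so far that $\Phi S(D_z)$ lies in the interior of $D^+_{\Phi(z)}$. By the fact quoted, there is a second combined map $S'$ with $S'\Phi S=\kappa_z$ on each $D_z$. Applying the same fact in a large disc, we find a compactly supported homeomorphism that agrees with $S'\Phi S$ on $\Delta_0$. Finally, conjugate it by a homeomorphism $\R^2\to\Delta$ that is the identity on $\Delta_0$.
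\end{proof}

\subsection{Construction of the map $\mathbf R$}\label{ss.R}

For each $k\in\N$ fix a nondecreasing $C^\infty$ function $b_k$ on $[0,\infty)$ that is constant on $[0,\frac12]$, vanishes on $[1,\infty)$, and has exactly $k-1$ critical points in $(\frac12,1)$. Put
\[U_{z,k}(\xi)=\varepsilon_{z,k}\,b_k(|\xi-z|/r_z),\qquad U_x=\sum_{z\in Z}U_{z,c_x(z)}.\]
Choose the constants $\varepsilon_{z,k}>0$ so that, when $z$ is the $n$-th point of $Z$, the function $U_{z,k}$ has $C^{n+n_0}$ norm at most $2^{-n-n_0}$. Here $n_0$ is any fixed positive integer. The series converges in $C^\infty$, uniformly over all colorings. So $U_x$ is smooth and depends continuously on $c_x$.

Let $f_x$ be the time-one map of the flow of $\nabla U_x$. Its non-fixed points are those where $\nabla U_x\ne0$. For each $z$ they form $c_x(z)$ concentric open annuli, whose union is dense in
\[C_z=\{\xi: r_z/2\le|\xi-z|\le r_z\}.\]
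On each of these annuli the flow moves points radially outward.

Let $d=\dim M$ and $\T=(S^1)^{d-2}$, a single point if $d=2$. A ball in $M$ contains an open set diffeomorphic to $\R^2\times\T$. Define $\mathbf R(x)$ to be $f_x\times\mathrm{id}$ on this set and the identity elsewhere. It is the time-one map of a gradient flow, for any Riemannian metric that is the product metric near $\overline\Delta\times\T$. The map $\mathbf R$ is Borel. For large $n_0$ its range lies in any prescribed neighborhood of the identity.

\subsection{The easy direction}

Suppose a homeomorphism $\Psi$ of $M$ conjugates $\mathbf R(x)$ to $\mathbf R(x')$. It maps non-fixed points to non-fixed points, and so it preserves the compact set $\overline{\bigcup_zC_z}\times\T$. The sets $C_z\times\T$ are connected and relatively clopen in this set. They are exactly its components that contain non-fixed points. Hence there is a bijection $\pi$ of $Z$ with
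\[\Psi(C_z\times\T)=C_{\pi(z)}\times\T.\]
Counting the components of the non-fixed set in $C_z\times\T$ gives $c_{x'}(\pi(z))=c_x(z)$.

We claim that $\pi$ is uniformly continuous. Let $z_n\ne z_n'$ be points of $Z$ with $|z_n-z_n'|\to0$. Since $Z$ is discrete, no point occurs infinitely often in either sequence. So the radii at $z_n$, $z_n'$, $\pi(z_n)$ and $\pi(z_n')$ tend to $0$. The distance between $C_{z_n}\times\T$ and $C_{z_n'}\times\T$ therefore tends to $0$. By uniform continuity of $\Psi$ on compact sets, so does the distance between their images. Hence $|\pi(z_n)-\pi(z_n')|\to0$.

The same argument applies to $\pi^{-1}$, so $\pi$ extends to a homeomorphism of $\overline Z$. By Theorem \ref{t.plane}, $x\,E\,x'$.

\subsection{Construction of conjugacy}

Suppose $x\,E\,x'$, and take $\Phi$ from Theorem \ref{t.plane}(2). The flows of $\nabla U_x$ on $D_z$ and of $\nabla U_{x'}$ on $D_{\Phi(z)}$ are radial and have the same number of annuli. On the open interval of radii of one annulus, either flow acts freely and transitively, in the increasing direction. Matching the time parameters gives an increasing conjugacy between corresponding intervals, and it extends to their endpoints. Together with a similarity between the inner discs, these maps define a radial homeomorphism $\kappa_z:D_z\to D_{\Phi(z)}$ that conjugates the flows.

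Lemma \ref{l.straight} extends all the $\kappa_z$ to a single homeomorphism with compact support in $\Delta$. It preserves $\bigcup_zD_z$, and both $f_x$ and $f_{x'}$ are the identity outside this set. So it conjugates $f_x$ to $f_{x'}$. Multiply it by the identity of $\T$ and extend by the identity to $M$. The result conjugates $\mathbf R(x)$ to $\mathbf R(x')$. This proves Theorem \ref{t.reduction}, and with it Theorem \ref{t.main}.

\begin{remark}\label{r.MS}
On a closed manifold, Morse--Smale gradient fields are dense among gradient fields \cite[Chapter 4]{PdM}, and their time-one maps are Morse--Smale diffeomorphisms. The maps $\mathbf R(x)$ have infinitely many fixed points, so they lie on the boundary of the Morse--Smale set. (The same observation is made in \cite{FG} for the reduction of $E_0$.) Thus $\sim_{top}$ restricted to that boundary is already bireducible with the complete orbit equivalence relation.
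\end{remark}

\subsection{Plane continua}

\begin{proof}[Proof of Theorem \ref{t.continua}]
Homeomorphism of compact metric spaces is bireducible with the complete orbit equivalence relation \cite{Zi}, which gives the upper bound.

For the lower bound, form $W_x$ from $\overline\Delta$ by replacing the interior of each $D_z$ with $c_x(z)+2$ equally spaced radii, one of them pointing to the right. Performing the replacements one at a time exhibits $W_x$ as a decreasing intersection of continua. So $W_x$ is a continuum. It depends continuously on $c_x$ in the Hausdorff metric.

If $x\,E\,x'$, apply Lemma \ref{l.straight} to the map $\Phi$ of Theorem \ref{t.plane}(2), with each $\kappa_z$ a dilation followed by a translation. The resulting homeomorphism takes $W_x$ onto $W_{x'}$.

For the converse, note that each $z\in Z$ has a neighborhood in $W_x$ that is a star with vertex $z$ and $c_x(z)+2\ge3$ arms. No other point of $W_x$ is the vertex of such a neighborhood. Indeed, any other point either lies inside one of the radii or lies in the closure of the planar interior of $W_x$. (The latter contains the open annuli between $D_z$ and $\partial D_z^+$.) So a homeomorphism from $W_x$ to $W_{x'}$ preserves $Z$ and the colors. It restricts to a homeomorphism of $\overline Z$, and $x\,E\,x'$ by Theorem \ref{t.plane}.
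\end{proof}

\section{Open questions}\label{s.questions}

Our diffeomorphisms have open sets of fixed points, and their dynamics is dissipative. The construction therefore does not settle the following questions.

\begin{enumerate}
\item Does Theorem \ref{t.main} hold for real-analytic diffeomorphisms of a closed manifold? Gorodetski asks in \cite{Open} whether conjugacy is Borel in that class.
\item Is conjugacy still complete on every dense $G_\delta$ subset of $\Diff^\infty(M)$, for $M$ closed of dimension at least two? Question 1 of \cite{FG} asks whether it is Borel on some such set.
\item Does Theorem \ref{t.main} hold for area preserving diffeomorphisms of surfaces? Does it hold for minimal diffeomorphisms of some closed manifold?
\end{enumerate}

\appendix
\section{Index of notation}

\begin{description}
\item[Section \ref{ss.statement}] $B_m$, $o_m$, $\Ed_m$, $\Ed$, $N$, $H$, $|h|_m$.
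\item[Section \ref{ss.free}] $F$, $\lev$, $\ind$, $T_m$, $V_m$, $\phi$, $K_m$, $\delta_k$.
\item[Section \ref{ss.trees}] $L_m(y)$, $m$-expression, pinch, $\|h\|$.
\item[Section \ref{ss.contour}] $e_m$, $\Omega_m$, $\Omega$, $\omega_m$, $\ell$, $\tp_x$, $\lambda$, $\mathcal F_m$.
\item[Section \ref{ss.Z}] $J_\omega$, $I_m$, $p_\omega$, $P$, grid cell, tower, $Z$, $c_x$.
\item[Sections \ref{ss.discs} and \ref{ss.R}] $D_z$, $D_z^+$, $\Delta$, $C_z$, $U_x$, $f_x$, $\mathbf R$.
\end{description}

\end{document}
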